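# Gauss–Manin complexes for all $A$-hypergeometric systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Steiner determined when the Euler–Koszul complex of an $A$-hypergeometric system is the Fourier–Laplace transform of a mixed Gauss–Manin system. This always holds for normal $A$, but fails in general. We construct an explicit complex of Gauss–Manin modules that works for every pointed $A$ and every parameter $\beta$. We deduce that the inverse Fourier–Laplace transform of the system underlies a mixed Hodge module exactly when $\beta$ is real, and we compute its Hodge filtration. We determine the composition factors of all Euler–Koszul homology modules, and their weights when $\beta$ is real. Finally, we bound the holonomic rank linearly in the volume, with the optimal coefficient.

## 1. Introduction

### 1.1. Notation

Let $A=(a_1,\dots,a_n)$ be a $d\times n$ integer matrix with $\mathbb ZA=\mathbb Z^d$, whose cone $\sigma=\mathbb R_{\ge0}A$ contains no line. Fix $\beta\in\mathbb C^d$.

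Let $D$ be the Weyl algebra in $x_j$ and $y_j=\partial/\partial x_j$. Put $R=\mathbb C[y]$, graded by $\deg y_j=a_j$, and put $V=\operatorname{Spec}R$, $S_A=\mathbb C[\mathbb NA]$ and $X_A=\operatorname{Spec}S_A\subset V$. Unless stated otherwise, we regard left $D$-modules as $D$-modules on $V$, with $\partial/\partial y_j=-x_j$. This is the inverse Fourier–Laplace transform.

Put $\mathfrak t=(\mathbb C^d)^*$, $B=\operatorname{Sym}\mathfrak t$ and $\mathfrak m=\mathfrak tB$. For $u\in\mathfrak t$ let $E_u=\sum_ju(a_j)x_jy_j$. If $N$ is a graded $R$-module, then $B$ acts $D$-linearly on $M(N)=D\otimes_RN=\mathbb C[x]\otimes N$ by
$$u\circ(Q\otimes\nu)=Q\,\bigl(E_u+u(\alpha-\beta)\bigr)\otimes\nu\qquad(\nu\in N_\alpha).$$
The Koszul complex $K(N)=\bigwedge^\bullet\mathfrak t\otimes M(N)$, in degrees $-d,\dots,0$, is the Euler–Koszul complex of [MMW]. Its homology is $H_i(N)=\operatorname{Tor}^B_i(M(N),\mathbb C)$. The module $H_0(S_A)$ is the $A$-hypergeometric system. We write it as $M_A(\beta)$ on $x$-space and as $\hat M_A(\beta)$ on $V$.

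A face $F$ is the set of columns lying in a face $\sigma_F$ of $\sigma$. Put $d_F=\dim\sigma_F$ and $\mathfrak t_F=(\mathbb CF)^*$. The ring $B_F=\operatorname{Sym}\mathfrak t_F$ is a quotient of $B$. The torus $T_F=\operatorname{Spec}\mathbb C[\mathbb ZF]$ is embedded by $\varphi_F:T_F\to V$ as an orbit of $X_A$. As in [St1], $f_+,f_\dagger,f^+,f^\dagger$ are the $D$-module versions of $f_*,f_!,f^!,f^*$.

### 1.2. The best previous results

**Gauss–Manin descriptions.** Extending [GKZ], Schulze and Walther [SW] proved that $K(S_A)\cong\varphi_{A+}(\mathcal O t^{-\beta})$ exactly when $\beta$ is not strongly resonant. Reichelt [Re] treated $\varphi_{A\dagger}$. Steiner [St1, Theorems 8.17, 8.19] characterized the parameters for which
$$K(S_A)\cong\varpi_\dagger\iota_+(\mathcal Ot^{-\beta})\quad\text{or}\quad K(S_A)\cong\varpi_+\iota_\dagger(\mathcal Ot^{-\beta}),\tag{1}$$
where $\varphi_A=\varpi\circ\iota$ is a factorization through an open subset of $V$. He later showed that the second condition implies the first [St2]. Both hold for all $\beta$ if $S_A$ is normal. Both can fail even for Cohen–Macaulay $S_A$.

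**Hodge structures.** Mixed Hodge module structures are known for the real parameters covered by (1); see [Re, RS, St2]. Reichelt and Walther ask about other parameters in the introduction of [RW]. Reichelt and Sevenheck [RS] computed the Hodge filtration for normal $A$ and a restricted set of "admissible" parameters.

**Composition factors.** Reichelt and Walther [RW] determined the composition factors and weights for normal $A$ and integral, not strongly resonant $\beta$. See also Fang [Fa].

**Rank.** Berkesch [Be] gave a combinatorial computation of the rank. Let $\operatorname{vol}(A)$ be the normalized volume of $\operatorname{conv}(0,A)$. The known general upper bounds are $4^d\operatorname{vol}(A)$ for homogeneous $A$ [SST] and $4^{d+1}\operatorname{vol}(A)$ otherwise; see [BF2]. The ratio of rank to volume can grow exponentially in $d$ [FF]. Its supremum is $2$ for $d=3$ [BF2], and it is $d-1$ for simple rank jumps when $d\ge3$ [BF1].

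### 1.3. New results

The idea is to replace the poset of orbits by a finer one. Let
$$P=\{(F,c): F\text{ a face},\ c\in\mathbb Z^d/\mathbb ZF,\ c\subset\beta+\mathbb CF\},$$
with $(F,c)\le(G,c')$ if $F\subset G$ and $c\subset c'$. This poset is finite and has greatest element $\top=(A,\mathbb Z^d)$. For $p=(F,c)$ put $|p|=d_F$. The set $P_{\ge p}$ is isomorphic to the poset of faces containing $F$. The upper set
$$U=\{(F,c)\in P: c\subset\mathbb NA+\mathbb ZF\}$$
records the sets $E_F(\beta)$ of Mutsumi Saito [Sa2].

For $p=(F,c)$, let $\mathcal L_p=\mathcal O_{T_F}t^{\alpha-\beta}$, with any $\alpha\in c$. Different cosets $c$ give non-isomorphic connections. Let $\mathcal L_p^m=\mathcal L_p\otimes B_F/\mathfrak m^m$, with the connection twisted by $-\sum u_i\,dt_i/t_i$. Here the $t_i$ are a basis of characters of $T_F$, and the $u_i$ are the dual basis of $\mathfrak t_F$. Put
$$\nabla_p^m=\varphi_{F+}\mathcal L_p^m,\qquad\nabla_p=\nabla_p^1,\qquad\Delta_p=\varphi_{F\dagger}\mathcal L_p,\qquad IC_p=\operatorname{im}(\Delta_p\to\nabla_p).$$
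These are regular holonomic modules, because $\varphi_F$ is an affine embedding. The $IC_p$ are simple and pairwise non-isomorphic.

**Theorem A.** *For every $A$ and $\beta$, the complex $K(S_A)$ is quasi-isomorphic to the explicit complex $\mathcal G(U)$ of §3, whose terms are*
$$\mathcal G(U)^i=\bigoplus_{\substack{p\le q,\ q\in U\\ |q|-|p|-k=i}}\textstyle\bigwedge^k\mathfrak t\otimes\nabla_p^{\,d+1-k}.$$
*It is the extension by zero of $\nabla_\top=\varphi_{A+}(\mathcal Ot^{-\beta})$ from $U$, in the following sense. There is a morphism $K(S_A)\to\nabla_\top$ that, for every face $F$, identifies $\varphi_F^\dagger K(S_A)$ with the sum of the summands indexed by $p\in U$ in*
$$\varphi_F^\dagger\nabla_\top\cong\bigoplus_{p=(F,c)\in P}\mathcal L_p\otimes\textstyle\bigwedge^\bullet\mathbb C^{d-d_F}.$$
*A holonomic complex supported on $X_A$ with such a morphism is unique up to unique isomorphism.*

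Steiner's mixed Gauss–Manin condition says that, over each face, $U$ contains all or none of the elements of $P$. In that case $U$ comes from an open union of orbits, and the uniqueness statement recovers the first isomorphism in (1).

For real $\beta$, let $S_A^\beta\subset\mathbb C[\mathbb Z^d]$ be spanned by those $t^\alpha$ for which, for some face $F$,
$$\alpha-\beta\in\operatorname{relint}\sigma_F\quad\text{and}\quad\alpha\in\mathbb NA+\mathbb ZF.$$
Mixed Hodge modules are algebraic and graded-polarizable, with complex coefficients [Sa1, SS]. We give $\mathcal L_p$ weight $-|p|$.

**Theorem B.** *The module $\hat M_A(\beta)$ underlies a mixed Hodge module if and only if $\beta\in\mathbb R^d$. For every such $\beta$:*

1. *$\mathcal G(U)$ is a complex of mixed Hodge modules.*
2. *$K(S_A)\cong K(S_A^\beta)$. The filtration*
$$\mathrm{Fil}_lK(S_A^\beta)=\bigoplus_k\textstyle\bigwedge^k\mathfrak t\otimes\mathbb C[x]_{\le l-k}\otimes S_A^\beta$$
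*is strict and induces the Hodge filtration on every $H_i(S_A)$.*
3. *If $A$ is homogeneous, then $M_A(\beta)$ itself underlies a mixed Hodge module.*

For the next theorem, recall the combinatorial intersection cohomology sheaves of [BBFK, BrL]. Fix a face $F$. Define graded modules $\mathcal I^F_G$ for $G\supset F$ as follows. Put $\mathcal I^F_F=B_F$. For $G\ne F$, let
$$\mathcal I^F_G\longrightarrow\varprojlim_{F\subset G'\subsetneq G}\mathcal I^F_{G'}\tag{2}$$
be a minimal graded free cover over $B_G$. Linear forms have degree $1$. For $p=(F,c)\in P$, set
$$J_p=\ker\Bigl(\mathcal I^F_A\longrightarrow\bigoplus_{G\supset F,\ c\not\subset\mathbb NA+\mathbb ZG}\mathcal I^F_G\Bigr).$$

**Theorem C.** *For every $A$, $\beta$ and $i$, all composition factors of $H_i(S_A)$ are among the $IC_p$, and*
$$[H_i(S_A):IC_p]=\dim\operatorname{Tor}^B_i(J_p,\mathbb C).$$
*If $\beta$ is real, then $\dim\operatorname{Tor}_i^B(J_p,\mathbb C)_k$ of these copies have weight $-|p|-2k$.*

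*If $\sigma$ is simplicial, then $J_p$ is a squarefree monomial ideal, and $[\hat M_A(\beta):IC_p]$ is the number of minimal elements of $U\cap P_{\ge p}$.*

Finally, put $s_e=\binom e{\lfloor e/2\rfloor}$.

**Theorem D.** *For every $A$ and $\beta$,*
$$\operatorname{rank}M_A(\beta)\le s_{d-1}\bigl(\operatorname{vol}(A)-1\bigr)+s_d.$$
*For every $d\ge2$ there is a sequence of matrices with $\operatorname{vol}(A)\to\infty$ and $\operatorname{rank}M_A(0)/\operatorname{vol}(A)\to s_{d-1}$.*

Thus the coefficient of the volume is optimal, and the supremum of rank over volume has order $2^d/\sqrt d$. We do not claim that the additive constant is optimal.

## 2. Modules attached to the poset

For a graded $S_A$-module $N$ and $p=(F,c)\in P$, put
$$N(p)=N[y_j^{-1}:a_j\in F]_\alpha\qquad(\alpha\in c).$$
This is an exact functor of $N$, independent of $\alpha$ up to canonical isomorphism.

If $N$ is finitely generated, then $K(N)$ is holonomic [MMW] and supported on $X_A$. Steiner's restriction formula [St1, Theorem 7.4] states that
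$$\varphi_F^\dagger K(N)\cong\bigoplus_{p=(F,c)\in P}\mathcal L_p\otimes N(p)\otimes\textstyle\bigwedge^\bullet\mathbb C^{d-d_F},\tag{3}$$
where the exterior algebra lies in degrees $\le0$ and has zero differential. Consequently
$$N(p)=0\text{ for all }p\in P\quad\Longrightarrow\quad K(N)\text{ is acyclic}.\tag{4}$$
By passing to direct limits, (4) holds without finite generation.

Choose $b\in\mathbb R^d$ such that, for all $\alpha\in\mathbb Z^d$ and all faces $F$,
$$\alpha-b\in\mathbb RF\iff\alpha-\beta\in\mathbb CF.$$
The vector $b=\operatorname{Re}\beta+\tau\operatorname{Im}\beta$ works for all but countably many real $\tau$, since each pair $(\alpha,F)$ excludes at most one value. For real $\beta$ we have $b=\beta$.

For $\alpha\in\mathbb Z^d\cap(b+\sigma)$, let $F_\alpha$ be the face with $\alpha-b\in\operatorname{relint}\sigma_{F_\alpha}$. Put $p_\alpha=(F_\alpha,\alpha+\mathbb ZF_\alpha)\in P$. Then $p_{\alpha+a_j}\ge p_\alpha$. Hence, for an upper set $Z\subset P$,
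$$N_Z=\operatorname{span}\{t^\alpha:\alpha\in b+\sigma,\ p_\alpha\in Z\}$$
is an $S_A$-submodule of $\mathbb C[\mathbb Z^d]$. It is finitely generated, since it lies in a translate of the normalization of $S_A$. For real $\beta$ we have $N_U=S_A^\beta$.

Call $Z$ *convex* if it is a difference of upper sets. The same formula then defines a subquotient $N_Z$ of $N_P$. These modules are shifted, non-normal analogues of Yanagawa's squarefree modules [Ya]. For $p=(F,c)$ write
$$N_p=N_{P_{\le p}}=\operatorname{span}\{t^\alpha:\alpha\in c\cap(b+\sigma_F)\}.$$
There are projections $N_p\to N_{p'}$ for $p'\le p$.

**Lemma 1.** *The space $N_Z(q)$ is $\mathbb C$ for $q\in Z$ and is zero otherwise. Moreover $K(S_A)\cong K(N_U)$.*

*Proof.* Let $q=(G,c)$ and $\alpha\in c$, and let $\varepsilon$ be the sum of the columns of $G$. Then $N(q)=\varinjlim_lN_{\alpha+l\varepsilon}$, and $p_{\alpha+l\varepsilon}=q$ for large $l$. This proves the first claim.

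By the definition of $U$, we have $S_A(q)=N_U(q)$ inside the line $\mathbb C[\mathbb Z^d](q)$. By (4), the inclusions $S_A\subset S_A+N_U\supset N_U$ induce quasi-isomorphisms. ∎

We now resolve $N_Z$ by the modules $N_p$. Choose incidence signs $\epsilon$ for the face lattice of $\sigma$, and pull them back to the covering relations $\lessdot$ of $P$.

Let $L=(L_p)$ be any system of modules with compatible restriction maps $L_p\to L_{p'}$ for $p'\le p$. For convex $Z$ put
$$C^j(Z;L)=\bigoplus_{p\le q,\ q\in Z,\ |q|-|p|=j}L_p.$$
For $\nu\in L_p$ in position $(p,q)$, define
$$\delta[\nu]_{p,q}=\sum_{p'\lessdot p}\epsilon(p,p')[\nu|_{p'}]_{p',q}+(-1)^{|p|}\sum_{q\lessdot q'\in Z}\epsilon(q',q)[\nu]_{p,q'}.$$
Every interval of $P$ is an interval of the face lattice, so $\delta^2=0$. If $Z'$ is an upper subset of $Z$, there is an exact sequence
$$0\to C(Z';L)\to C(Z;L)\to C(Z\setminus Z';L)\to0.\tag{5}$$

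Write $L(Z)=H^0C(Z;L)$. After multiplying the $(q,q)$ component by $(-1)^{|q|(|q|+1)/2}$, this becomes the module of families $(\nu_q)_{q\in Z}$ with $\nu_q|_p=\nu_p$ whenever $p\lessdot q\in Z$. Here $\nu_p$ is read as $0$ if $p\notin Z$. For a lower set $Z$ it is $\varprojlim_ZL$.

**Lemma 2.** *The complex $C(Z;N_\bullet)$ is a resolution of $N_Z$.*

*Proof.* Send $t^\alpha\in N_Z$ to the family that equals $t^\alpha$ at each $q\ge p_\alpha$ and is zero elsewhere. By convexity, this is an $R$-linear map to $H^0C(Z;N_\bullet)$.

In degree $\alpha$, the complex has one basis vector for each chain $p_\alpha\le p\le q$ with $q\in Z$. Filter it by $|q|$. For fixed $q$ we obtain the augmented cellular chain complex of a polytope with face lattice $[p_\alpha,q]$. This is acyclic unless $q=p_\alpha$. So the cohomology vanishes if $p_\alpha\notin Z$. Otherwise it is one-dimensional, lies in degree $0$, and is spanned by the image of $t^\alpha$. ∎

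## 3. The Gauss–Manin complex

Filter $M(N)=\mathbb C[x]\otimes N$ by degree in $x$, and filter $K(N)$ as in Theorem B. Fix $p=(F,c)$ and write $M_p=M(N_p)$. If $u$ vanishes on $F$, then $u\circ(1\otimes t^\alpha)=0$ in $M_p$. So $B$ acts on $M_p$ through $B_F$.

**Lemma 3.** *There is a graded vector space $\Xi_p$ with $M_p\cong B_F\otimes\Xi_p$ as filtered $B_F$-modules.*

*Proof.* We first recall the standard argument that $N_p$ is Cohen–Macaulay of dimension $d_F$; compare [BG]. After a translation, its degrees are $\mathbb ZF\cap(\lambda+\sigma_F)$ for some $\lambda\in\mathbb RF$. This set depends only on the ceilings of the integral facet forms of $\sigma_F$ at $\lambda$. We may therefore assume that $k\lambda\in\mathbb ZF$ for some integer $k>0$.

The map $\gamma\mapsto k(\gamma-\lambda)$ makes $N_p$ a direct summand of $\mathbb C[\mathbb ZF\cap\sigma_F]$, regarded as a finite module over itself through $t^\gamma\mapsto t^{k\gamma}$. This ring is Cohen–Macaulay by Hochster's theorem.

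Thus $\operatorname{gr}M_p=\mathbb C[x]\otimes N_p$ is Cohen–Macaulay of dimension $n+d_F$ over the commutative ring $\mathbb C[x,y]$. An element $u\in\mathfrak t_F$ acts on it by $\sum_{a_j\in F}u(a_j)x_jy_j$. Over the orbit of a face $G\subset F$, these forms impose $d_G$ independent linear conditions on $x$. Their common zero set in the support therefore has dimension $n$.

It follows that the higher Koszul homology of a basis of $\mathfrak t_F$ vanishes. A nonnegatively graded $B_F$-module with $\operatorname{Tor}_1(-,\mathbb C)=0$ is free. Lift a homogeneous basis of $\operatorname{gr}M_p$. ∎

**Lemma 4.** *There are $B$-linear isomorphisms of $D$-modules $M_p/\mathfrak m^mM_p\cong\nabla_p^m$, compatible as $m$ varies.*

*Proof.* Let $\mathbb C[c]=\operatorname{span}\{t^\alpha:\alpha\in c\}$. Let $y_j$ act on it by $t^{a_j}$ if $a_j\in F$, and by zero otherwise.

Pass to right modules using the invariant volume form on $T_F$ and the form $dy_1\cdots dy_n$ on $V$. Then $\mathcal L_p^m=\mathbb C[c]\otimes B_F/\mathfrak m^m$, and the invariant vector field $\xi_u$ acts by
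$$(t^\alpha\otimes g)\,\xi_u=t^\alpha\otimes\bigl(u-u(\alpha-\beta)\bigr)g.$$
By the definition of the transfer module, $\varphi_{F+}\mathcal L^m_p$ is the quotient of $D\otimes_R\mathcal L_p^m$ by the relations $QE_u\otimes\ell=Q\otimes\ell\xi_u$. These relations equate $u\circ$ with multiplication by $u$. Hence
$$\nabla_p^m=M(\mathbb C[c])\otimes_BB/\mathfrak m^m.$$

Both $N_p(q)$ and $\mathbb C[c](q)$ are $\mathbb C$ for $q\le p$ and zero otherwise. By (4), all groups $\operatorname{Tor}^B_i(M(\mathbb C[c]/N_p),\mathbb C)$ vanish. By induction on length, they also vanish with $B/\mathfrak m^m$ in place of $\mathbb C$. So the inclusion $N_p\subset\mathbb C[c]$ induces the required isomorphism. ∎

The projections $N_p\to N_{p'}$ now give maps $\nabla_p^m\to\nabla_{p'}^m$. We call them *residue maps*; Lemma 6 explains the name.

For a $B$-module $M$, let $\operatorname{Kos}'(M)$ be the quotient of its Koszul complex with terms $\bigwedge^k\mathfrak t\otimes M/\mathfrak m^{d+1-k}M$. Define
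$$\mathcal G(Z)=\operatorname{Tot}\operatorname{Kos}'\bigl(C(Z;M_\bullet)\bigr).$$
By Lemma 4, $\mathcal G(U)$ has the terms listed in Theorem A. Its differential consists of signed identity maps, residue maps, and multiplications by elements of $\mathfrak t$.

Grade $\bigwedge^\bullet\mathfrak t\otimes B_F$ by exterior degree plus polynomial degree. Its homology is $\bigwedge^\bullet\ker(\mathfrak t\to\mathfrak t_F)$, which lies in degrees at most $d$. The quotient $\operatorname{Kos}'(B_F)$ is exactly the sum of the graded pieces of degree at most $d$. Therefore
$$\textstyle\bigwedge^\bullet\mathfrak t\otimes B_F\to\operatorname{Kos}'(B_F)\quad\text{is a graded quasi-isomorphism.}\tag{6}$$
Each filtration step of $K(N)$ is exact in $N$. So Lemmas 2 and 3, together with (6), give **filtered** quasi-isomorphisms
$$K(N_Z)\longrightarrow\operatorname{Tot}K\bigl(C(Z;N_\bullet)\bigr)\longrightarrow\mathcal G(Z),\tag{7}$$
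where $\mathcal G(Z)$ has the quotient filtration. They are compatible with (5).

**Proof of Theorem A.** Lemma 1 and (7) give $K(S_A)\cong\mathcal G(U)$. Lemmas 3 and 4 for $p=\top$ give $K(N_P)\cong\nabla_\top$. We obtain a distinguished triangle
$$K(N_U)\to\nabla_\top\to K(N_{P\setminus U})\xrightarrow{+1}.$$
By (3) and Lemma 1, the restriction of the first term to an orbit involves exactly the $\mathcal L_p$ with $p\in U$. That of the third term involves exactly those with $p\notin U$. So the first arrow has the stated property.

For $p\ne q$ we have $\operatorname{Hom}(\Delta_p,\nabla_q[k])=0$ for all $k$. If the faces differ, this follows from adjunction and base change. If they agree, it holds because a nontrivial connection $\mathcal Ot^\lambda$ on a torus has no de Rham cohomology.

Let $X\to\nabla_\top$ also have the stated property. The orbit stratification expresses $X$ as an iterated extension of shifts of $\Delta_p$ with $p\in U$. Since $P\setminus U$ is a lower set, $\mathcal G(P\setminus U)$ is an iterated extension of shifts of $\nabla_q$ with $q\notin U$. Hence $\operatorname{Hom}(X,K(N_{P\setminus U})[k])=0$ for all $k$.

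The morphism $X\to\nabla_\top$ therefore lifts uniquely to $K(N_U)$. The lift is an isomorphism on every orbit, so it is an isomorphism. ∎

## 4. Hodge theory

In this section $\beta=b$ is real, and Hodge filtrations are indexed as for right modules.

The connection $\mathcal L_p$ is unitary. We make it a Hodge module of weight $-|p|$ whose Hodge filtration jumps at $0$. For the trivial connection on $T_F$, this is $\mathbb C^H[d_F](d_F)$. Give $\mathfrak t$ and $\mathfrak t_F$ Hodge type $(-1,-1)$.

Then $\mathcal L_p^m$ is the tensor product of $\mathcal L_p$ with the usual truncated logarithmic variation, which is admissible. Its Hodge filtration is the filtration by polynomial degree in $B_F/\mathfrak m^m$. Thus each $\nabla^m_p$ is a mixed Hodge module. The multiplications $\mathfrak t\otimes\nabla_p^m\to\nabla_p^{m+1}$ and the projections $\nabla_p^{m+1}\to\nabla_p^m$ are morphisms of mixed Hodge modules.

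We use one standard description of direct images ([Sa1, §3, especially Proposition 3.11]; see [SS] for complex coefficients). Let $j$ be the inclusion of the complement of a normal crossing divisor, and let $L$ be an admissible variation there. Then the filtered de Rham complex of $j_*L$ is represented by the logarithmic de Rham complex of the filtered Deligne extension whose residues have eigenvalues in $[0,1)$.

**Lemma 5.** *The $l$-th step of the Hodge filtration of $\nabla_p^m$ is the image of $\mathbb C[x]_{\le l}\otimes N_p$.*

*Proof.* Take a smooth projective subdivision of the cone $\sigma_F^\vee$. It defines a smooth toric variety $Y\supset T_F$ and a projective morphism $\pi:Y\to V$ extending $\varphi_F$. The logarithmic tangent bundle of $Y$ is $\mathcal O_Y\otimes\mathfrak t_F$.

Let $\mathcal N$ be the following line bundle on $Y$. Its sections on an invariant chart are spanned by the $t^\alpha$ with $\alpha\in c$ and $\langle\alpha-\beta,v\rangle\ge0$ for every ray $v$ of that chart. The Deligne extension of $\mathcal L_p^m$, tensored with logarithmic top forms, is $\mathcal N\otimes B_F/\mathfrak m^m$. So the filtered module $\nabla_p^m$ is computed by
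$$R\pi_*\Bigl(\mathcal N\otimes B_F/\mathfrak m^m\otimes\textstyle\bigwedge^\bullet\mathfrak t_F\otimes_{\mathcal O_Y}\pi^*\mathcal D_V\Bigr),\tag{8}$$
with the Spencer differential and the tensor product filtration. Each filtration step of each term is a direct sum of copies of $\mathcal N$.

We have $H^0(Y,\mathcal N)=N_p$. By [CLS, Theorem 9.1.3], $H^i(Y,\mathcal N)_\alpha$ is the reduced cohomology $\tilde H^{i-1}$ of the full subcomplex of the fan on the rays with $\langle\alpha-\beta,v\rangle<0$. This subcomplex is a deformation retract of the convex set
$$\{v\in\sigma_F^\vee:\langle\alpha-\beta,v\rangle<0\}.$$
Indeed, one shrinks the coordinates along the other rays to zero and then rescales. So the subcomplex is empty or contractible, and $H^i(Y,\mathcal N)=0$ for $i>0$.

The Hodge filtration is therefore the image of the filtration on the global sections of the degree zero term of (8). Restriction to $T_F$ identifies the map from this term to $\nabla_p^m$ with the one in Lemma 4. Thus the $l$-th step is the image of
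$$\sum_{i+k\le l}\mathbb C[x]_{\le i}\cdot(\operatorname{Sym}^k\mathfrak t_F)\circ N_p.$$
Since $u\circ$ raises the degree in $x$ by at most one, this sum equals $\mathbb C[x]_{\le l}\otimes N_p$. ∎

**Lemma 6.** *The residue maps are morphisms of mixed Hodge modules.*

*Proof.* It suffices to treat $p'=(F',c')\lessdot p=(F,c)$. We construct a surjection of mixed Hodge modules and then compare it with the residue map.

Let $T'=\operatorname{Spec}\mathbb C[\mathbb ZF\cap\mathbb RF']$, and let $\nu:T'\to T_{F'}$ be the natural finite étale cover. Choose a splitting
$$\operatorname{Spec}\mathbb C[\mathbb ZF\cap(\sigma_F+\mathbb RF')]\cong\mathbb A^1\times T'\supset\mathbb G_m\times T'=T_F.$$
The map $\varphi_F$ extends to $g:\mathbb A^1\times T'\to V$, and the restriction of $g$ to $0\times T'$ is $\varphi_{F'}\nu$. Since $g$ is affine and quasi-finite, $g_*$ is exact.

Because $c'\subset c$, the quotient map $B_F\to B_{F'}$ gives a surjection
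$$\mathcal L_p^m\to\mathbb C^H_{\mathbb G_m}[1](1)\boxtimes\nu^*\mathcal L_{p'}^m.$$
Take its direct image to $\mathbb A^1\times T'$, and compose with the residue $j_*\mathbb C^H_{\mathbb G_m}[1](1)\to\mathbb C^H_{\{0\}}$. Then apply $g_*$ and compose with the trace of $\nu$. The result is a surjection of mixed Hodge modules $r:\nabla_p^m\to\nabla^m_{p'}$.

By Lemmas 3 and 5, the zeroth Hodge steps of these modules are $N_p$ and $N_{p'}$. So $r$ restricts to an $R$-linear map $N_p\to N_{p'}$. This map preserves degrees, because $t^\alpha$ is a generalized eigenvector of each $E_u$ with eigenvalue $u(\beta-\alpha)$.

Such a map is given by scalars $\kappa_\alpha$, indexed by the degrees of $N_{p'}$, with $\kappa_\alpha=\kappa_{\alpha+a_j}$ for $a_j\in F'$. Any two of these degrees have a common translate by $\mathbb NF'$, so all the scalars are equal. Since $N_p$ generates $\nabla_p^m$ over $D$, the map $r$ is a scalar multiple of the residue map. The scalar is nonzero because $r$ is surjective. ∎

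**Proof of Theorem B.** For real $\beta$, Lemma 6 proves part 1. By Lemma 5, the Hodge filtration of $\mathcal G(U)$ is the filtration in (7). Complexes of mixed Hodge modules are strict, so (7) and Lemma 1 prove part 2.

Suppose $A$ is homogeneous. Then $\sum x_jy_j$ is one of the $E_u$, and it acts locally finitely on $\hat M_A(\beta)$. So this module is monodromic. On monodromic regular holonomic modules, the Fourier–Laplace transform is a composition of inverse images and a vanishing cycle functor, and hence lifts to mixed Hodge modules ([Br]; see [RW, §4] and [CD]). This proves part 3.

Conversely, the restriction of $\hat M_A(\beta)$ to the open orbit is $\mathcal Ot^{-\beta}$. A polarizable variation of rank one is unitary, which forces $\beta\in\mathbb R^d$. ∎

## 5. Composition factors

We show that the multiplicity spaces of the modules $\nabla_q^m$ satisfy the recursion (2). The link between unipotent sheaves on a toric variety and pure sheaves on a fan comes from the Koszul duality of Braden and Lunts [BL]. The argument below is direct.

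**Proof of Theorem C.** Fix a simple holonomic module $S$, with injective hull $E$ in the category of $D$-modules. The functor $\omega(M)=\operatorname{Hom}_D(M,E)^*$ is exact, and $\dim\omega(M)=[M:S]$ for holonomic $M$. Hats will denote $\mathfrak m$-adic completion.

*Step 1: a system of free modules.* For $q=(G,c)$ put $L_q=\varprojlim_m\omega(\nabla_q^m)$. The residue maps make these into a system on $P$.

By exactness, $\omega(\nabla^{m+1}_q)/\mathfrak m^m=\omega(\nabla_q^m)$. Since $\nabla_q^m$ is an iterated extension of $\dim(B_G/\mathfrak m^m)$ copies of $\nabla_q$,
$$\dim\omega(\nabla_q^m)=\dim\omega(\nabla_q)\cdot\dim(B_G/\mathfrak m^m).$$
By Nakayama's lemma, $\omega(\nabla^m_q)$ is free over $B_G/\mathfrak m^m$. So $L_q$ is a finite free $\hat B_G$-module, with $L_q/\mathfrak m^m=\omega(\nabla_q^m)$.

*Step 2: homology as Tor.* By Step 1 and (6), for every convex $Z$,
$$\omega(\mathcal G(Z))=\operatorname{Tot}\operatorname{Kos}'C(Z;L)\simeq C(Z;L)\otimes^{\mathbf L}_{\hat B}\mathbb C.$$
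By (7), this complex has no cohomology in positive degrees. Apply Nakayama's lemma to the highest nonzero cohomology of $C(Z;L)$. It follows that $C(Z;L)$ has cohomology only in degree $0$. Thus
$$\omega(H_i(N_Z))=\operatorname{Tor}_i^{\hat B}(L(Z),\mathbb C),\tag{9}$$
compatibly with (5). For $Z=P_{\le q}$ and $Z'=\{q\}$, the sequence (5) now gives an exact sequence
$$0\to L(\{q\})\to L_q\to\varprojlim_{r<q}L_r\to0.\tag{10}$$

*Step 3: minimality.* By (3) and Lemma 1, $\varphi_{G'}^\dagger K(N_{\{q\}})=0$ for every face $G'\ne G$. Hence
$$K(N_{\{q\}})\cong\Delta_q\otimes\textstyle\bigwedge^\bullet\mathbb C^{d-d_G}.$$
The inclusion $N_{\{q\}}\subset N_q$ becomes an equality after inverting the $y_j$ with $a_j\in G$. On $H_0$ it therefore induces a nonzero map $\Delta_q\to\nabla_q$, whose image is $IC_q$.

By (9), the image of $L(\{q\})$ in $L_q/\mathfrak mL_q$ is $\omega(IC_q)$. So, unless $S\cong IC_q$, the surjection in (10) is a minimal free cover over $\hat B_G$.

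*Step 4: identification.* If $S$ is none of the $IC_q$, induction on $|q|$ gives $L=0$. By (9), $S$ does not occur in any $H_i(S_A)$.

Now let $S=IC_p$ with $p=(F,c)$. The same induction gives $L_q=0$ unless $q\ge p$. Also $L_p=\hat B_F$, since $[\nabla_p:IC_p]=1$. Identify $P_{\ge p}$ with the faces containing $F$. Uniqueness of minimal free covers then identifies $L$, inductively, with the completion of $\mathcal I^F$. By (5),
$$L(U)=\ker\Bigl(L_\top\to\varprojlim_{P\setminus U}L\Bigr)=\hat J_p.$$
The multiplicity formula follows from (9) and Lemma 1.

*Step 5: weights.* For real $\beta$, use instead the functor $\omega(M)=\operatorname{Hom}_D(IC_p,\operatorname{gr}^WM)$ on mixed Hodge modules. It is exact, because $\operatorname{gr}^W$ is exact and pure Hodge modules have semisimple underlying $D$-modules.

Put weight $-|p|-2k$ in degree $k$. Then $\mathfrak t$ acts with degree $1$, the residue maps have degree $0$ by Lemma 6, and $\omega(\nabla_p)$ lies in degree $0$. Steps 1–4 apply with limits taken in graded modules. They give $L\cong\mathcal I^F$ and a graded isomorphism (9).

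*Step 6: simplicial cones.* Use the rays of $\sigma$ as coordinate axes. Compatible polynomials on a union of coordinate subspaces extend to the ambient space, so $\mathcal I_G^F=B_G$. Thus $J_p$ is the ideal of the union of the subspaces $\mathbb CG$ corresponding to $P_{\ge p}\setminus U$. Its minimal monomial generators correspond to the minimal elements of $U\cap P_{\ge p}$. ∎

**Example 1.** Take $A=\begin{pmatrix}1&1&0\\0&1&2\end{pmatrix}$ and $\beta=0$. Then $P$ has five elements, two of which lie over the ray through $(0,2)$. The set $U$ omits only the odd coset over this ray. So (1) fails, as in [St1, §8].

Here $S_A^\beta=S_A$. Thus $\hat M_A(0)$ is a mixed Hodge module whose Hodge filtration is the order filtration on $V$. It has length five, with weights $-3,-2,-1,-1,0$.

**Example 2.** Take the classical rank jump $A=\begin{pmatrix}1&1&1&1\\0&1&3&4\end{pmatrix}$, $\beta=(1,2)$. Then $U$ omits only the element $o$ over the vertex, and $J_o=\mathfrak m$. So $IC_o=\mathbb C[x]$ occurs twice in $M_A(\beta)$, and $H_1(S_A)\cong\mathbb C[x]$.

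## 6. The rank

**Proof of the upper bound in Theorem D.** Put $N=N_U$. By Lemma 1, the rank is the dimension over $\mathbb C(x)$ of the joint cokernel on $\mathbb C(x)\otimes N$ of the operators
$$u\circ t^\alpha=u(\alpha-\beta)t^\alpha+\sum_ju(a_j)x_jt^{\alpha+a_j}.$$
We degenerate these operators, starting with the Newton filtration as in [Ad], and then count.

Let $h(z)=\min\{\sum z_j: z=\sum z_ja_j,\ z_j\ge0\}$ for $z\in\sigma$. A small generic perturbation of the weight vector $(1,\dots,1)$ gives a regular triangulation $\Sigma$ of $\sigma$. The function $h$ is linear on each cone of $\Sigma$, and each ray of $\Sigma$ has a chosen generator $a_j$ with $h(a_j)=1$. Hence the maximal cones $\delta$ satisfy $\sum_\delta|\det\delta|=\operatorname{vol}(A)$. Let $g$ be a convex homogeneous function on $\sigma$ whose domains of linearity are these cones.

*First degeneration.* Filter $N$ by the level $h(\alpha-b)$. Only finitely many degrees lie below any given level. Each $u\circ$ raises the level by at most one. Keeping only the terms that raise it by exactly one cannot decrease the dimension of the cokernel. At each level we now have the cokernel of a finite matrix over $\mathbb C[x]$.

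*Second degeneration.* For $\varepsilon>0$, set $x_j=\varepsilon^{g(a_j)}$ for the chosen ray generators, and set the other $x_j$ to zero. Use the basis $e_\alpha=\varepsilon^{g(\alpha-b)}t^\alpha$. The term taking $e_\alpha$ to $e_{\alpha+a_j}$ acquires the factor
$$\varepsilon^{\,g(a_j)+g(\alpha-b)-g(\alpha+a_j-b)}.$$
The exponent is nonnegative. It vanishes exactly when $a_j$ and $\alpha-b$ lie in a common cone.

Let $\varepsilon\to0$. Specialization and passage to a limit cannot increase the rank of a matrix. So it suffices to bound the joint cokernel over $\mathbb C$ of the operators $\sum_ju(a_j)X_j$, summed over the rays. Here $X_je_\alpha=e_{\alpha+a_j}$ if $a_j$ and $\alpha-b$ lie in a common cone, and $X_je_\alpha=0$ otherwise.

*Counting.* Regular triangulations are shellable [Zi, Lecture 8]. For a shelling $\delta_1,\dots,\delta_r$, we have
$$\delta_i^\circ:=\delta_i\setminus\bigcup_{l<i}\delta_l=\Bigl\{\sum_{j\in\delta_i}z_ja_j: z_j\ge0,\ \ z_j>0\text{ for }j\in R_i\Bigr\},$$
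where $R_i$ is a set of rays of $\delta_i$ that is nonempty for $i>1$.

The spans of the $e_\alpha$ with $\alpha-b\in\bigcup_{l\ge i}\delta_l^\circ$ form a filtration stable under all $X_j$. On its $i$-th quotient, $X_j=0$ for $j\notin\delta_i$. Our operators there span the same space as the $X_j$ with $j\in\delta_i$. The total cokernel has dimension at most the sum of the dimensions of the cokernels on these quotients.

Split the $i$-th quotient according to the $|\det\delta_i|$ cosets of $\sum_{j\in\delta_i}\mathbb Za_j$. Each coset meets $b+\delta_i^\circ$ in a set $v+\sum_{j\in\delta_i}\mathbb Na_j$. Let $e$ be the number of zero coordinates of $v-b$ in the basis $(a_j)_{j\in\delta_i}$.

For $\alpha=v+\sum n_ja_j$, the face $F_\alpha$ depends only on which of these $e$ coordinates have $n_j>0$. The same is true of $p_\alpha$, since $\alpha+\mathbb ZF_\alpha=v+\mathbb ZF_\alpha$. So the condition $p_\alpha\in U$ defines a monomial ideal generated by squarefree monomials in $e$ variables. Its contribution to the cokernel is its number of minimal generators. By Sperner's theorem, this is at most $s_e$.

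There are $\operatorname{vol}(A)$ pairs $(i,v)$. The case $e=d$ forces $v=b$ and $i=1$, so it occurs at most once. Every other pair contributes at most $s_{d-1}$. ∎

**Proof of sharpness.** Put $k=\lceil(d-1)/2\rceil$. Choose distinct primes $\ell_J$, indexed by the $(k-1)$-element subsets $J\subset\{1,\dots,d-1\}$. Set
$$m=\prod_J\ell_J,\qquad m_i=\prod_{J\ni i}\ell_J.$$
Let $\mathbf e_0,\dots,\mathbf e_{d-1}$ be the standard basis, and let $A$ have the columns
$$m\mathbf e_0,\qquad\mathbf e_i,\qquad\mathbf e_i+m_i\mathbf e_0\qquad(1\le i\le d-1).$$
Its cone is the positive orthant. The polytope $\operatorname{conv}(0,A)$ lies over a unimodular simplex, and its fibres over the vertices have lengths $m,m_1,\dots,m_{d-1}$. Hence $\operatorname{vol}(A)=m+\sum m_i$.

For $I\subset\{1,\dots,d-1\}$, let $G_I$ be the face spanned by $\mathbf e_0$ and the $\mathbf e_i$ with $i\in I$. Then
$$\mathbb ZG_I\cap\mathbb Z\mathbf e_0=\Bigl(\prod_{J\supset I}\ell_J\Bigr)\mathbb Z\mathbf e_0.$$
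In particular $\mathbb ZA=\mathbb Z^d$.

Take $\beta=0$ and $F=G_\emptyset$. For a unit $c$ modulo $m$, let $p_c=(F,c\mathbf e_0+\mathbb ZF)$. Since $G_I$ is a face, $c\mathbf e_0\in\mathbb NA+\mathbb ZG_I$ if and only if $c\mathbf e_0\in\mathbb ZG_I$. This holds exactly when $|I|\ge k$. By Theorem C, $IC_{p_c}$ has multiplicity $\binom{d-1}k=s_{d-1}$.

On $x$-space, $IC_{p_c}=D/D(x_1y_1+c/m,\,y_2,\dots,y_n)$ has rank one. Summing over the units $c$ gives
$$\frac{\operatorname{rank}M_A(0)}{\operatorname{vol}(A)}\ \ge\ s_{d-1}\,\frac{\prod_J(1-1/\ell_J)}{1+\sum_im_i/m}.$$
Each $i$ is omitted by some $J$, so $m_i/m\to0$ as all the primes tend to infinity. The right side then tends to $s_{d-1}$. Together with the upper bound, this proves Theorem D. ∎
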